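\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hn}{\mathcal H^{n-1}}

\begin{document}

\title{\bf Boundary partial regularity of optimal transport maps with non-convex targets in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quadratic optimal transport map between the uniform measures on two bounded $C^2$ domains in $\R^n$. If the source is uniformly convex then, whatever the shape of the target, the map is $C^{1,\alpha}$ up to the boundary near every boundary point outside a closed set of surface measure zero. For a general source this holds on the positively curved part of the boundary that lies on the convex hull. It can fail on the rest of the boundary, even when the target is convex and the map is a homeomorphism between the closures.
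\end{abstract}

\section{Introduction}

We study the regularity at the boundary of the convex solution of
\begin{equation}\label{eq:MA}
\det D^2u=1\quad\text{in } X,\qquad Du(X)=Y,
\end{equation}
where $n\geq2$ and $X,Y\subset\R^n$ are bounded open sets with $C^2$ boundaries and equal volume. Problem \eqref{eq:MA} is understood in the sense of Brenier \cite{Br}: the map $T=Du$ pushes Lebesgue measure on $X$ forward to Lebesgue measure on $Y$. Thus $T$ is the optimal map for the quadratic cost. We fix $0<\alpha<1$ and denote by $\Sigma$ the closed set of points of $\partial X$ near which $T$ is not $C^{1,\alpha}$ up to the boundary. The problem of boundary partial regularity is to decide when
\begin{equation}\label{eq:goal}
\Hn(\Sigma)=0 .
\end{equation}
We prove \eqref{eq:goal} for every uniformly convex $X$ and every $Y$. We also show that it can fail for convex $Y$ when $X$ is not convex. In the interior theory the roles are the opposite ones, since there it is the convexity of the target that matters.

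The proof has two parts. We first find conditions at a single boundary point which force regularity nearby. We then check them at almost every point, using the semiconvexity of the trace of $u$ on $\partial X$.

When both domains are convex, $\Sigma$ is empty. For uniformly convex domains this goes back to Delano\"e, Caffarelli and Urbas \cite{De,C2,U}. The assumptions were weakened by Chen, Liu and Wang \cite{CLW}, and further by Collins and Tong \cite{CT}. If $Y$ is not convex, $T$ may be discontinuous \cite{C1,J}. It is still smooth outside a relatively closed subset of $X$ of measure zero, by the results of Figalli, Figalli and Kim, De Philippis and Figalli, and Goldman and Otto \cite{F1,FK,DF,GO}. For smooth data, this subset was recently shown to have dimension at most $n-1$ \cite{CLLLW}. These statements give no information on $\Sigma$, because $\partial X$ itself has dimension $n-1$. More is known for special shapes, such as planar polygonal targets \cite{CLL,MR}, or sources with convex holes and convex targets \cite{AC}.

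Boundary $\varepsilon$-regularity theorems were proved by Chen and Figalli \cite{CF} and by Miura and Otto \cite{MO}. They give regularity near a boundary point at which $T$ is known to be close to an affine map. In the interior, such closeness holds almost everywhere by Alexandrov's theorem. On $\partial X$ that theorem controls only the tangential directions, and it does not exclude a degenerate tangential Hessian. Boundary partial regularity was raised in \cite{CF}, and it is stated as an open problem in the introduction of \cite{MO}. Like \cite{MO}, we work with constant densities.

In Section \ref{sec:point} we show that a boundary point is regular if $u$ and its Legendre transform grow almost quadratically there, and we derive this growth from tangential information. The main case is that of a positively curved point, where only an upper bound on the trace of $u$ is available. Here we use the idea behind the monotonicity formula of Collins and Tong \cite{CT}. Their formula is for two convex domains. In our situation the tangential bound makes the relevant part of $Y$ star-shaped about a slightly displaced center, and this suffices for an asymptotic version of the formula. The reduction to an interior problem by reflection follows a familiar pattern, see \cite{CF}.

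Section \ref{sec:partial} contains the main results. Theorem \ref{th:simple} concerns boundary points at which $T$ and $T^{-1}$ have unique limits. Almost every such point is regular if it is positively curved, or if its tangential Hessian is nondegenerate. Theorem \ref{th:main} needs no assumption on $T$. It states that almost every positively curved point on the convex hull of $X$ is regular, which gives \eqref{eq:goal} for uniformly convex $X$. To our knowledge, it was not known before that $T$ always has even one regular boundary point. Finally, Theorem \ref{th:counter} gives smooth planar domains, with $Y$ convex and $T:\overline X\to\overline Y$ a homeomorphism, for which $\Sigma$ is a Cantor set of positive length. We do not decide whether \eqref{eq:goal} holds for convex sources whose Gauss curvature vanishes on a set of positive measure.

\section{Notation and Definitions}

We write $x=(x',x_n)\in\R^{n-1}\times\R$. The open ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. Lebesgue measure is $|\cdot|$. On $\partial X$, ``almost every'' refers to $\Hn$. A quantity is $O(\rho^{a-})$ if, for each $\varepsilon>0$, it is $O(\rho^{a-\varepsilon})$ as $\rho\to0$. For a convex function $f$, $\partial f$ is the subdifferential and $D^2f$ is the Alexandrov Hessian.

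We take $u$ convex and Lipschitz in all of $\R^n$, and put
\[
v(y)=\max_{x\in\overline X}\{x\cdot y-u(x)\}.
\]
Let $\Gamma\subset\overline X\times\overline Y$ be the support of the optimal plan. It is compact and projects onto $\overline X$ and onto $\overline Y$. For $(x,y)\in\Gamma$,
\begin{equation}\label{eq:dual}
y\in\partial u(x),\qquad x\in\partial v(y),\qquad u(x)+v(y)=x\cdot y .
\end{equation}
Hence $Dv=T^{-1}$ a.e.\ in $Y$. By Alexandrov's theorem and \eqref{eq:dual},
\begin{equation}\label{eq:inverse}
D^2v(T(x))\,D^2u(x)=I\quad\text{for a.e. }x\in X .
\end{equation}

\begin{definition}
A point $x_0\in\partial X$ is \emph{regular} if $T$ extends to a $C^{1,\alpha}$ map on $\overline X\cap B_r(x_0)$ for some $r>0$. It is \emph{simple} if there is $y_0$ such that $(x_0,y_0)$ is the only pair $(x,y)\in\Gamma$ with $x=x_0$ or $y=y_0$.
\end{definition}

After a rotation, $X$ is locally of the form $\{x_n>\gamma(x')\}$ with $\gamma\in C^2$. A point $x=(x',\gamma(x'))$ is \emph{positively curved} if $D^2\gamma(x')>0$. Put
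\[
\varphi(x')=u(x',\gamma(x')),\qquad N(x')=(-D\gamma(x'),1).
\]
If $y\in\partial u(x)$, then
\[
\varphi(z')\geq\varphi(x')+\big(y'+y_nD\gamma(x')\big)\cdot(z'-x')-C|z'-x'|^2 .
\]
So $\varphi$ is semiconvex, and therefore twice differentiable a.e. At such a point $x'$ we define
\begin{equation}\label{eq:line}
\ell(x',s)=(D\varphi(x'),0)+sN(x'),\qquad A(x',s)=D^2\varphi(x')-sD^2\gamma(x').
\end{equation}
Every $y\in\partial u(x)$ equals $\ell(x',y_n)$, and for $z\in\partial X$,
\begin{equation}\label{eq:taylor}
u(z)-u(x)-y\cdot(z-x)=\tfrac12A(x',y_n)(z'-x')\cdot(z'-x')+o(|z-x|^2).
\end{equation}
In particular $A(x',y_n)\geq0$. If $x$ is simple and $(x,y)\in\Gamma$, we call this matrix the \emph{tangential Hessian} at $x$.

To \emph{normalize} at a pair $(x_0,y_0)\in\Gamma$ with $x_0\in\partial X$, we translate $X$ and $Y$, subtract an affine function from $u$, and rotate, so that
\begin{equation}\label{eq:normal}
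x_0=y_0=0,\qquad u,v\geq0,\qquad u(0)=v(0)=0,\qquad \gamma(0)=0,\quad D\gamma(0)=0 .
\end{equation}

We use the following classical facts about a convex function $w$ and its Monge--Amp\`ere measure $E\mapsto|\partial w(E)|$, see \cite{F2}. Almost every $x\in\R^n$ belongs to $\partial w(y)$ for at most one $y$. The measure is weakly continuous under locally uniform convergence. If $\Omega$ is a bounded convex domain, $w\in C(\overline\Omega)$ and $w=1$ on $\partial\Omega$, then
\begin{equation}\label{eq:alex}
(1-w(y))^n\leq C_n(\operatorname{diam}\Omega)^{n-1}\operatorname{dist}(y,\partial\Omega)\,|\partial w(\Omega)| .
\end{equation}
If in addition the measure is a positive constant multiple of Lebesgue measure, then $w\in C^\infty(\Omega)$ by the theorem of Pogorelov and Cheng--Yau \cite{CY}.

\section{Growth estimates and pointwise regularity}\label{sec:point}

Throughout this section \eqref{eq:normal} holds. When $0\in\partial Y$, we denote by $\nu$ the inner unit normal of $Y$ at $0$. The following assumptions will be used.

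\medskip
\noindent$(H1)$ The point $0$ is simple. Equivalently, for $(x,y)\in\Gamma$ we have $x\to0$ if and only if $y\to0$.

\medskip
\noindent$(H2)$ $u(x)\leq C|x|^2$ for $x\in\partial X$ near $0$.

\medskip
\noindent$(H3)$ $0\in\partial Y$, and near $0$ we have $Y=\{d>0\}$, where $d\in C^2$, $Dd(0)=\nu$ and
\[
D^2d(y)\,\xi\cdot\xi\leq C|\xi'|^2\quad\text{for all }\xi\in\R^n .
\]

The first lemma is the case of unit densities and unit radius of Theorem 1.1 in \cite{MO}.

\begin{lemma}\label{le:MO}
There is $\varepsilon_0=\varepsilon_0(n,\alpha)>0$ with the following property. Let $U,V$ be bounded open sets of equal volume, with $C^{1,\alpha}$ boundaries and outer unit normals $\nu_U,\nu_V$. Let $S$ be the optimal map from $U$ to $V$. Suppose that $0\in\partial U\cap\partial V$, that $\nu_U(0)=\nu_V(0)$, and that $\partial U\cap B_1$ and $\partial V\cap B_1$ are connected. Suppose also that $S(U\cap B_{1/2})\subset B_1$ and $S^{-1}(V\cap B_{1/2})\subset B_1$ up to null sets, and that
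\[
\int_{U\cap B_1}|S(x)-x|^2dx+[\nu_U]_{C^\alpha(\partial U\cap B_1)}^2+[\nu_V]_{C^\alpha(\partial V\cap B_1)}^2\leq\varepsilon_0 .
\]
Then $S\in C^{1,\alpha}(\overline{U\cap B_{1/16}})$.
\end{lemma}

\begin{theorem}\label{th:criterion}
Suppose that $(H1)$ holds and $0\in\partial Y$. Suppose that for every $\varepsilon>0$ there is a neighborhood of $0$ in which
\begin{equation}\label{eq:growth}
u(x)\geq|x|^{2+\varepsilon}\quad\text{on }\overline X,\qquad v(y)\geq|y|^{2+\varepsilon}\quad\text{on }\overline Y .
\end{equation}
Then $0$ is a regular point.
\end{theorem}

\begin{proof}
By \eqref{eq:dual}, \eqref{eq:growth} and $(H1)$,
\begin{equation}\label{eq:holder}
|x|=O(|y|^{1-})\quad\text{and}\quad|y|=O(|x|^{1-})\qquad\text{for }(x,y)\in\Gamma .
\end{equation}

\emph{Step 1: we may assume $\nu=e_n$.} Suppose $\nu_n\leq0$. For a large fixed $M$ and small $s>0$, the point $x=-s\nu+Ms^2e_n$ lies in $X$. If $(x,y)\in\Gamma$, then $\nu\cdot y\geq-C|y|^2$, so
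\[
u(x)\leq x\cdot y\leq Cs|y|^2+Ms^2|y|=O(s^{3-}).
\]
This contradicts \eqref{eq:growth}. Hence $\nu_n>0$. With $b=\nu'/\nu_n$, the changes of variables $x\mapsto(x'-x_nb,x_n)$ and $y\mapsto(y',y_n+b\cdot y')$ preserve $x\cdot y$, volume and our hypotheses. In the new variables both $X$ and $Y$ are, near $0$, epigraphs of $C^2$ functions which vanish at $0$ together with their gradients.

\emph{Step 2: reflection.} Write $\hat x=(x',|x_n|)$. Fix a small $r>0$ and define
\[
w(y)=\max\{x\cdot y-u(\hat x):\ \hat x\in\overline X\cap\overline B_r\}.
\]
The function $w$ is convex, nonnegative and even in $y_n$, and $w\leq v$ on $\{y_n\geq0\}$. By \eqref{eq:growth}, $w(y)=O(|y|^{2-})$. So the Lipschitz constant of $w$ in $B_\rho$ is $O(\rho^{1-})$.

Let $(x,y)\in\Gamma$ with $|y|\leq\rho$. Then $\hat x\in\overline X$, $\hat y\in\overline Y$, and $|\hat x-x|+|\hat y-y|=O(\rho^{2-})$. By \eqref{eq:holder}, $u$ has a subgradient of size $O(\rho^{1-})$ at $\hat x$, and so does $v$ at $\hat y$. Therefore $u(\hat x)\leq u(x)+O(\rho^{3-})$ and $v(\hat y)\leq v(y)+O(\rho^{3-})$. It follows that
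\begin{equation}\label{eq:approx}
w(z)\geq x\cdot z-u(x)-O(\rho^{3-})\quad\text{for all }z,\qquad w(y)\leq v(y)+O(\rho^{3-}).
\end{equation}
Taking $z=y$ gives $w(y)\geq v(y)-O(|y|^{3-})$ on $\overline Y$. Each $z$ near $0$ with $z_n\geq0$ is within distance $C|z|^2$ of $\overline Y$. Thus, for every $\varepsilon>0$,
\begin{equation}\label{eq:wgrowth}
|z|^{2+\varepsilon}\leq w(z)\leq|z|^{2-\varepsilon}\quad\text{near }0 .
\end{equation}

\emph{Step 3: the equation for $w$.} We claim that, uniformly over Borel sets $E\subset B_\rho$,
\begin{equation}\label{eq:measure}
|\partial w(E)|=|E|+O(\rho^{(n+1)-}).
\end{equation}
Let $G^+$ be the set of $x\in X\cap B_r$ at which $u$ is differentiable, $x_n>0$ and $T(x)\cdot e_n>0$. For $x\in G^+$ and $y=T(x)$ we have $w(y)\geq x\cdot y-u(x)=v(y)\geq w(y)$. Hence $x\in\partial w(y)$. Let $G$ be the union of $G^+$ and its mirror image, and extend $T|_{G^+}$ by reflection to a map $\widehat T$ on $G$. Then $x\in\partial w(\widehat T(x))$ on $G$. Up to null sets, $\widehat T$ is a measure preserving bijection of $G$ onto a set $G^*$.

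Almost every point of $B_\rho\cap\{x_n>0\}$ which is not in $G$ either lies outside $X$, or is mapped into $Y\cap\{y_n\leq0\}$. By \eqref{eq:holder} and Step 1, these points form a set of measure $O(\rho^{(n+1)-})$. The same argument applies to $G^*$, so
\[
|B_\rho\setminus G|+|B_\rho\setminus G^*|=O(\rho^{(n+1)-}).
\]
Almost every $x$ lies in $\partial w(y)$ for at most one $y$. Hence $\partial w(E)\cap G=\widehat T^{-1}(E)$ up to a null set, and this set has measure $|E\cap G^*|$. Since $\partial w(E)$ lies in a ball about $0$ of radius $O(\rho^{1-})$, the claim follows.

\emph{Step 4: blow-up.} Let $M_h$ be the positive definite matrix for which the largest ellipsoid inscribed in $\Omega_h:=M_h^{-1}\{w<h\}$ is a unit ball. Then $\Omega_h\subset B_{2n}$ by John's lemma. By uniqueness of the ellipsoid, $M_h$ commutes with the reflection in $\{y_n=0\}$. By \eqref{eq:wgrowth}, all its eigenvalues are $h^{1/2+o(1)}$ as $h\to0$. Put $w_h(y)=w(M_hy)/h$ and $\kappa_h=h^{-n}(\det M_h)^2$. By \eqref{eq:measure},
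\[
|\partial w_h(E)|=\kappa_h\big(|E|+o(1)\big)\quad\text{uniformly for }E\subset\Omega_h .
\]
Since $0\leq w_h\leq1$ in a unit ball, $\kappa_h\leq C$. Since $w_h(0)=0$, \eqref{eq:alex} gives $\kappa_h\geq c$ and $\operatorname{dist}(0,\partial\Omega_h)\geq c$.

Along a sequence $h_k\to0$, the sets $\Omega_{h_k}$ converge to a convex domain $\Omega\ni0$, $\kappa_{h_k}\to\kappa>0$, and $w_{h_k}\to w_\infty$ locally uniformly in $\Omega$. The limit solves $\det D^2w_\infty=\kappa$, and it equals $1$ on $\partial\Omega$ by \eqref{eq:alex}. So it is smooth. It is also even in $y_n$ and has its minimum $0$ at the origin. Let $H=D^2w_\infty(0)$. If $r_k\to0$ slowly enough, then $r_k^{-2}w_{h_k}(r_kH^{-1/2}y)\to|y|^2/2$ locally uniformly in $\R^n$. We may require $r_k\geq1/|\log h_k|$.

Let $\delta_k=r_k^2h_k$, and let $L_k$ be the positive multiple of $r_kM_{h_k}H^{-1/2}$ with determinant $\delta_k^{n/2}$. The factor tends to $1$, because $\det H=\kappa$. The matrix $L_k$ commutes with the reflection, its singular values are $\delta_k^{1/2+o(1)}$, and
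\begin{equation}\label{eq:limit}
W_k(y):=\delta_k^{-1}w(L_ky)\to\tfrac12|y|^2\quad\text{locally uniformly in }\R^n .
\end{equation}

\emph{Step 5: conclusion.} Let $X_k=\delta_k^{-1}L_k^TX$ and $Y_k=L_k^{-1}Y$. The map $T_k(x)=L_k^{-1}T(\delta_kL_k^{-T}x)$ preserves measure and is the gradient of a convex function. So it is the optimal map from $X_k$ to $Y_k$. In $B_2$, both domains are epigraphs of functions which vanish at $0$ with their gradients, and whose second derivatives are $O(\delta_k^{1/2-})$.

Let $(x,y)$ be in the support of the rescaled plan, with $\min\{|x|,|y|\}\leq1$. By \eqref{eq:holder}, the corresponding pair in $\Gamma$ has size $O(\delta_k^{1/2-})$. Hence \eqref{eq:approx} and \eqref{eq:dual} give, uniformly over such pairs,
\begin{equation}\label{eq:subgrad}
W_k(z)\geq W_k(y)+x\cdot(z-y)-o(1)\quad\text{for all }z .
\end{equation}
If $|x|\leq1$, the choice $z=0$ gives $W_k(y)\leq|y|+o(1)$. By \eqref{eq:limit} and convexity, $W_k(z)\geq(\frac32-o(1))|z|$ for $|z|\geq3$. So $|y|\leq3$ in all cases, for large $k$. Now take $z=y+\sigma e$ in \eqref{eq:subgrad}, with $|e|=1$ and $0<\sigma<1$. We get $(x-y)\cdot e\leq\sigma/2+o(1)/\sigma$. Thus $|x-y|\to0$ uniformly, and Lemma \ref{le:MO} applies to $T_k$ for large $k$.
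\end{proof}

\begin{remark}\label{re:smooth}
If $\partial X$ and $\partial Y$ are $C^\infty$, then in Theorem \ref{th:criterion} the map $T$ is $C^\infty$ up to the boundary near $0$. Indeed, $\det DT=1$, so $T$ extends to a local $C^1$ diffeomorphism. By $(H1)$ it maps $\overline X$ onto $\overline Y$ near $0$. Thus $u$ is a $C^{2,\alpha}$ solution of a uniformly elliptic equation with the boundary condition $Du\in\partial Y$, which is oblique by Step 1. Schauder theory \cite{GT} applies.
\end{remark}

We now derive \eqref{eq:growth} from tangential information. The first of the next two lemmas is standard.

\begin{lemma}\label{le:volume}
If $S\subset X$ is convex and $u\leq h$ on $S$, then $|S|\leq C_nh^{n/2}$. The same holds for $v$ and convex subsets of $Y$.
\end{lemma}

\begin{proof}
We may assume $|S|>0$. By John's lemma, $S$ contains an open ellipsoid $z+E$, with $E$ centered at $0$ and $|S|\leq n^n|E|$. Since $0\leq u\leq h$ there, $T$ maps $z+\frac12E$ into $2hE^\circ$, where $E^\circ$ is the polar of $E$. Hence $2^{-n}|E|\leq(2h)^n|B_1|^2/|E|$.
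\end{proof}

\begin{lemma}\label{le:tangential}
Suppose that $(H2)$ holds. Then, for $y\in\R^n$ and $x\in\overline X$ near $0$,
\begin{equation}\label{eq:yprime}
|y'|^2\leq Cv(y),
\end{equation}
\begin{equation}\label{eq:xn}
x_n\leq C\big(\sqrt{u(x)}+|x'|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Using the point $(z',\gamma(z'))$ in the definition of $v$, we get $v(y)\geq z'\cdot y'-C|z'|^2$. The choice $z'=y'/(2C)$ gives \eqref{eq:yprime}.

Let $h>u(x)$ be small. To prove \eqref{eq:xn} with $h$ in place of $u(x)$, we may assume $x_n\geq M(h+|x'|^2)$ with $M$ large. Let $\Delta$ be the simplex with vertices $x$, $0$ and $(\sqrt h\,e_i,\gamma(\sqrt h\,e_i))$, $1\leq i\leq n-1$. Then $u\leq Ch$ on $\Delta$. The vertices other than $x$ lie on the graph of a linear function with gradient $O(\sqrt h)$. So $|\Delta|\geq c\,h^{(n-1)/2}x_n$. The points $z$ of $\frac12(x+\Delta)$ satisfy $z_n\geq x_n/2-Ch$ and $|z'|^2\leq h+|x'|^2$, so they lie in $X$. Lemma \ref{le:volume} gives $x_n\leq C\sqrt h$.
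\end{proof}

\begin{theorem}\label{th:nondeg}
Suppose that $(H1)$ and $(H2)$ hold, that $0\in\partial Y$ with $\nu_n>0$, and that $u(x)\geq c|x|^2$ for $x\in\partial X$ near $0$. Then $0$ is a regular point.
\end{theorem}

\begin{proof}
Let $x\in\overline X$ be near $0$, let $z=(x',\gamma(x'))$, and let $(z,y)\in\Gamma$. By \eqref{eq:yprime}, $|y'|^2\leq Cz\cdot y\leq C(|x'||y'|+|x'|^2)$. Hence $|y'|\leq C|x'|$. Since $y\in\overline Y$ is near $0$ and $\nu_n>0$, we have $y_n\geq-C|y'|$. By convexity and \eqref{eq:xn},
\[
u(x)\geq u(z)+y_n(x_n-z_n)\geq c|x'|^2-C|x'|\big(\sqrt{u(x)}+|x'|^2\big).
\]
So $|x'|^2\leq Cu(x)$, and \eqref{eq:xn} gives $|x|^2\leq Cu(x)$.

By \eqref{eq:dual} and $(H1)$, it follows that $|x|\leq C|y|$ on $\Gamma$ near the origin. Hence $v(y)\leq C|y|^2$ on $\overline Y$ near $0$. The proof of \eqref{eq:xn} now applies to $v$ and $Y$, and gives
\[
-C|y|^2\leq\nu\cdot y\leq C\big(\sqrt{v(y)}+|y|^2\big)\quad\text{for }y\in\overline Y\text{ near }0 .
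\]
Together with \eqref{eq:yprime} and $\nu_n>0$, this yields $|y|^2\leq Cv(y)$. Theorem \ref{th:criterion} applies.
\end{proof}

At a positively curved point the lower bound on the trace of $u$ is not needed. The proof uses the following inequality twice, once for $u$ and once for $v$.

\begin{lemma}\label{le:radial}
Let $f$ be convex and Lipschitz in $\R^n$. Let $D$ be a bounded open set with $\lambda D\subset D$ for $0<\lambda<1$. Let $\omega\geq0$ be continuous and homogeneous of degree $m\geq0$. Then, for $t>0$,
\[
t\int_D\omega\,\big(x\cdot Df+D^2f\,x\cdot x\big)\,e^{-tx\cdot Df}dx\leq(n+m)\int_D\omega\,e^{-tx\cdot Df}dx .
\]
\end{lemma}

\begin{proof}
For a unit vector $\theta$, the set $\{r>0:r\theta\in D\}$ is an interval $(0,R)$, possibly empty. The function $g(r)=\partial_rf(r\theta)$ is bounded and nondecreasing. Hence $F(r)=r^{n+m}e^{-trg(r)}$ has bounded variation, and the singular part of its derivative is nonpositive. Therefore
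\[
0\leq F(R-)-F(0+)\leq\int_0^Rr^{n+m-1}\big(n+m-trg-tr^2g'\big)e^{-trg}\,dr .
\]
For a.e.\ $(r,\theta)$ we have $rg=x\cdot Df$ and $r^2g'=D^2f\,x\cdot x$ at $x=r\theta$. Multiply by $\omega(\theta)$ and integrate in $\theta$.
\end{proof}

\begin{theorem}\label{th:curved}
Suppose that $(H1)$--$(H3)$ hold and that $\partial X$ is positively curved at $0$. Then $0$ is a regular point.
\end{theorem}

\begin{proof}
Fix $r>0$ such that $X_0=X\cap B_r$ is convex and $x_n>0$ on $\overline{X_0}\setminus\{0\}$. Then $u>0$ on $\overline{X_0}\setminus\{0\}$. Otherwise $u$ would vanish on a segment $[0,x]$ with $x_n>0$, and \eqref{eq:xn} would fail near $0$ on this segment.

\emph{Step 1: moments.} Put $\psi(x)=x\cdot Du(x)$. For $h>0$ and $|e|=1$ let
\[
S_h=\{x\in X_0:u(x)<h\},\qquad a_h(e)=\sup_{S_h}|x\cdot e| .
\]
By convexity, $u(x)\leq\psi(x)\leq u(2x)$. Thus $\psi\leq h$ on $\frac12S_h$. Also $S_{\lambda h}\subset\lambda S_h$ for $\lambda\geq1$. Since $S_h$ is convex, $\int_{S_h}|x\cdot e|^mdx$ is comparable to $|S_h|a_h(e)^m$. Let $t=1/h$. Splitting $X_0$ into the sets $S_{(k+1)h}\setminus S_{kh}$, we obtain for integers $j,m\geq0$
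\begin{equation}\label{eq:moments}
\begin{split}
\int_{X_0}|x\cdot e|^m(t\psi)^je^{-t\psi}dx&\leq C\,|S_h|\,a_h(e)^m,\\
\int_{X_0}|x\cdot e|^me^{-t\psi}dx&\geq c\,|S_h|\,a_h(e)^m,
\end{split}
\end{equation}
where $c$ and $C$ depend only on $n,j,m$.

Let $Z(t)=\int_{X_0}e^{-t\psi}dx$. Let $\E$ denote the mean with respect to the probability measure $e^{-t\psi}dx/Z(t)$ on $X_0$, and set
\[
\Psi=t\psi,\qquad P=t\,D^2u\,x\cdot x .
\]
Both are nonnegative, and Lemma \ref{le:radial} gives
\begin{equation}\label{eq:xside}
\E[\Psi+P]\leq n .
\end{equation}

\emph{Step 2: the inequality on the target side.} We prove that, for $0<\varepsilon<1$,
\begin{equation}\label{eq:mono}
\limsup_{t\to\infty}\Big(4\,\E\Psi+2\varepsilon\,\E(\Psi-P)_+\Big)\leq2n+n\varepsilon^2 .
\end{equation}
Fix $K\geq1$ and $0<\sigma<1$. For a small $\eta>0$ let
\[
D_t=\{y\in Y\cap B_\eta:v(y)<K/t\}.
\]
By \eqref{eq:yprime} and $(H3)$, there is $C_0$, independent of $K$, $\eta$ and $t$, such that
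\[
D^2d(z)(y-y_*)\cdot(y-y_*)\leq C_0K/t\quad\text{if }z\in B_\eta,\ y\in D_t,\ |y_*|^2\leq K/t .
\]
Using $(H1)$, we choose $\eta$ so that $(x,y)\in\Gamma$ and $|y|<\eta$ imply $|x|<\min\{r,\sigma/(C_0K)\}$. We take $y_*=(C_0K/t)\nu$ and let $t$ be large.

The point $y_*$ lies in $Y$, and $v(y_*)=o(|y_*|)$ by \eqref{eq:dual} and $(H1)$. So $y_*\in D_t$. Moreover $d(y_*)=(1+o(1))C_0K/t$. For $y\in D_t$ and $0\leq\lambda\leq1$ this gives
\[
d\big(y_*+\lambda(y-y_*)\big)\geq(1-\lambda)d(y_*)+\lambda d(y)-\lambda(1-\lambda)\frac{C_0K}{2t}>0 .
\]
Since $v$ is convex, $D_t$ is star-shaped about $y_*$. We apply Lemma \ref{le:radial} to $v$ on $D_t$, with center $y_*$, and substitute $y=T(x)$. With $G=T^{-1}(D_t)\subset X_0$ and
\[
\Psi_*=t\,x\cdot(y-y_*),\qquad Q=t\,D^2v(y)(y-y_*)\cdot(y-y_*),
\]
the result is $\int_G(\Psi_*+Q)e^{-\Psi_*}dx\leq n\int_Ge^{-\Psi_*}dx$. By the choice of $\eta$, we have $|\Psi_*-\Psi|\leq\sigma$ on $G$. Therefore
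\begin{equation}\label{eq:yside}
\E[(\Psi+Q)\mathbf 1_G]\leq e^{2\sigma}(n+\sigma)\leq n+C\sigma .
\end{equation}

If $x\in X_0\setminus G$, then either $v(T(x))\geq K/t$, or $|T(x)|\geq\eta$. In the second case $u(x)$ is bounded below by a positive constant. Since $\psi=u+v\circ T$, in both cases $\Psi\geq K$ for large $t$. By \eqref{eq:moments},
\begin{equation}\label{eq:tail}
\E[\Psi\mathbf 1_{X_0\setminus G}]\leq K^{-1}\E\Psi^2\leq C/K .
\end{equation}

By \eqref{eq:inverse} and the Cauchy--Schwarz inequality, $PQ\geq\Psi_*^2$ a.e.\ on $G$. Hence $Q\geq2\lambda\Psi_*-\lambda^2P$ for every $\lambda$. Taking $\lambda=1+\varepsilon$ where $P<\Psi$, and $\lambda=1$ elsewhere, we get
\[
P+Q\geq2\Psi+2\varepsilon(\Psi-P)_+-\varepsilon^2\Psi-4\sigma\quad\text{on }G .
\]
We add \eqref{eq:xside} and \eqref{eq:yside}, insert this bound, and use \eqref{eq:tail} outside $G$. This gives
\[
4\,\E\Psi+2\varepsilon\,\E(\Psi-P)_+\leq2n+n\varepsilon^2+C(\sigma+K^{-1})
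\]
for large $t$, with $C=C(n)$. Since $K$ and $\sigma$ were arbitrary, \eqref{eq:mono} follows.

\emph{Step 3: growth of $u$.} For a function $F$ of $t$, write $\langle F\rangle_\tau=(\log\tau)^{-1}\int_1^\tau F\,dt/t$. We have $\E\Psi=-tZ'/Z$. By \eqref{eq:moments} and Lemma \ref{le:volume}, $Z(\tau)\leq C\tau^{-n/2}$. Hence $\liminf_{\tau\to\infty}\langle\E\Psi\rangle_\tau\geq n/2$. Then \eqref{eq:mono} gives $\limsup_{\tau\to\infty}\langle\E(\Psi-P)_+\rangle_\tau\leq n\varepsilon/2$ for every $\varepsilon$. So
\begin{equation}\label{eq:defect}
\langle\E(\Psi-P)_+\rangle_\tau\to0\quad\text{as }\tau\to\infty .
\end{equation}

Let $\omega=(x\cdot e)^2$ and $Z_e(t)=\int_{X_0}\omega e^{-t\psi}dx$. Lemma \ref{le:radial} gives $\E[\omega(\Psi+P)]\leq(n+2)\E\omega$. We also have $2\Psi\leq\Psi+P+(\Psi-P)_+$ and $(\Psi-P)_+\leq\Psi$. By the Cauchy--Schwarz inequality,
\[
-\frac{tZ_e'}{Z_e}=\frac{\E[\omega\Psi]}{\E\omega}\leq\frac{n+2}2+\frac{\big(\E[\omega^2\Psi]\big)^{1/2}}{2\,\E\omega}\,\big(\E(\Psi-P)_+\big)^{1/2}.
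\]
By \eqref{eq:moments}, the last quotient is at most $C(n)$. We integrate against $dt/t$ and use \eqref{eq:defect} and Jensen's inequality. This gives $Z_e(\tau)\geq\tau^{-(n+2)/2-o(1)}$, uniformly in $e$. By \eqref{eq:moments} again,
\[
|S_h|\,a_h(e)^2\geq h^{(n+2)/2+o(1)}\quad\text{as }h\to0 .
\]
Since $|S_h|\leq Ch^{n/2}$ and $0\in\overline{S_h}$, the width of $S_h$ in every direction is at least $h^{1/2+o(1)}$. By John's lemma, $S_h$ contains a ball of radius $h^{1/2+o(1)}$. The volume bound then forces $\operatorname{diam}S_h\leq h^{1/2-o(1)}$. This is the first inequality in \eqref{eq:growth}.

\emph{Step 4: growth of $v$.} By Step 3, \eqref{eq:dual} and $(H1)$, we have $v(y)=O(|y|^{2-})$ on $\overline Y$. Fix $0<\varepsilon<\frac12$, let $h$ be small, and put $\rho=h^{1/2+\varepsilon}$. On the ball $B=B_{\rho/4}(\rho\nu)$ we have $d\geq\rho/2$ and $v\leq h$. Let $y\in\overline Y$ be near $0$ with $v(y)\leq h$. For $z\in B$ and $0\leq\lambda\leq\frac12$, $(H3)$ and \eqref{eq:yprime} give
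\[
d\big(z+\lambda(y-z)\big)\geq\rho/4-C|y'-z'|^2\geq\rho/4-Ch>0 .
\]
These points form a convex subset of $Y$ on which $v\leq h$. Its volume is at least $c\rho^{n-1}|y-\rho\nu|$. By Lemma \ref{le:volume}, $|y|\leq Ch^{1/2-(n-1)\varepsilon}$. As $\varepsilon$ is arbitrary, this is the second inequality in \eqref{eq:growth}. Theorem \ref{th:criterion} completes the proof.
\end{proof}

\section{Partial regularity}\label{sec:partial}

We now check the assumptions of Section \ref{sec:point} at almost every point. A classical radial solution shows that some restriction on the points is necessary.

\begin{example}\label{ex:shell}
Let $X=\{1<|x|<2^{1/n}\}$ and $Y=B_1$. Then $T(x)=(|x|^n-1)^{1/n}x/|x|$, and $\Sigma$ is the whole inner sphere. This sphere is collapsed to one point, so none of its points is simple. Theorem \ref{th:counter} will show that excluding such a collapse does not restore \eqref{eq:goal}.
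\end{example}

The next lemma describes how the lines $s\mapsto\ell(x',s)$ of \eqref{eq:line} can touch $\partial Y$. We fix a chart of $\partial X$ and a function $d_0\in C^2(\R^n)$ with $Y=\{d_0>0\}$ and $Dd_0\neq0$ on $\partial Y$.

\begin{lemma}\label{le:sard}
For almost every $x'$ the following holds for all $s\in\R$. Suppose that $y=\ell(x',s)\in\partial Y$ and $Dd_0(y)\cdot N(x')=0$. Let $\xi\in\R^{n-1}$ consist of the first $n-1$ components of $Dd_0(y)$. Then

(a) $\xi\neq0$ and $A(x',s)\xi=0$;

(b) if $D^2d_0(y)N(x')\cdot N(x')=0$, then $D^2\gamma(x')\,\xi\cdot\xi=0$.
\end{lemma}

\begin{proof}
We first note a consequence of Sard's theorem in one variable. Let $F(x',s)$ be a $C^1$ function. Then for a.e.\ $x'$, and for all $s$,
\begin{equation}\label{eq:sard}
F=\partial_sF=0\quad\Longrightarrow\quad D_{x'}F=0 .
\end{equation}
Indeed, near a zero of $F$ with $\partial_iF\neq0$, the zero set is a $C^1$ graph $x_i=\Xi(x'',s)$, where $x''$ denotes the other components of $x'$. On this graph, $\partial_sF=0$ means $\partial_s\Xi=0$. For each $x''$, the critical values of $\Xi(x'',\cdot)$ form a null set. Fubini's theorem and a countable covering give \eqref{eq:sard}.

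The map $D\varphi$ is locally of bounded variation. By \cite[Section 6.6]{EG}, there is a $C^1$ map $g$ with $g=D\varphi$ and $Dg=D^2\varphi$ outside a set of arbitrarily small measure. So it suffices to prove the lemma with $g$ and $Dg$ in place of $D\varphi$ and $D^2\varphi$, at the points where they agree. Then $\ell$ is $C^1$, with
\begin{equation}\label{eq:dl}
D_{x'}\ell\,\zeta=(A\zeta,0),\qquad\partial_s\ell=N .
\end{equation}
The functions $F_1=d_0(\ell)$ and $F_2=\partial_sF_1=Dd_0(\ell)\cdot N$ are $C^1$.

Since $Dd_0(y)\neq0$ is orthogonal to $N$, we have $\xi\neq0$. Applying \eqref{eq:sard} to $F_1$ gives $A\xi=0$, which is (a). Under the hypothesis of (b), \eqref{eq:sard} applies to $F_2$ and gives
\[
0=D_{x'}F_2\cdot\xi=D^2d_0(y)(A\xi,0)\cdot N-D^2\gamma\,\xi\cdot\xi=-D^2\gamma\,\xi\cdot\xi .\qedhere
\]
\end{proof}

\begin{theorem}\label{th:simple}Let $X,Y\subset\R^n$ be bounded $C^2$ open sets of equal volume. For almost every simple point $x_0\in\partial X$ the following hold.

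(a) $x_0$ is regular if and only if the tangential Hessian at $x_0$ is positive definite.

(b) If $\partial X$ is positively curved at $x_0$, then $x_0$ is regular.

\noindent In particular, if $T$ extends to a homeomorphism of $\overline X$ onto $\overline Y$, then (a) and (b) hold at almost every point of $\partial X$.
\end{theorem}

\begin{proof}
At a regular point $D^2u>0$, so the tangential Hessian is positive definite. Now let $x_0$ be a simple point at which \eqref{eq:taylor} and Lemma \ref{le:sard} hold. Assume that it is positively curved or that its tangential Hessian is positive definite. We normalize as in \eqref{eq:normal}. Then $(H1)$ and $(H2)$ hold.

We claim that
\begin{equation}\label{eq:ray}
-te_n\notin\overline Y\quad\text{for all small }t>0 .
\end{equation}
Otherwise there are pairs $(x,-te_n)\in\Gamma$ with $t\downarrow0$. By $(H1)$, $x\neq0$ and $x\to0$. Since $0\leq u(x)\leq-tx_n$, we have $\gamma(x')\leq x_n\leq0$. This is impossible in the positively curved case. In the other case it gives $x'\neq0$ and $u(x)=o(|x'|^2)$. Let $z=(x',\gamma(x'))$ and $(z,y)\in\Gamma$. Then $|z-x|\leq C|x'|^2$ and $y\to0$, so
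\[
u(z)\leq u(x)+y\cdot(z-x)=o(|x'|^2).
\]
This contradicts \eqref{eq:taylor}, and \eqref{eq:ray} is proved.

By \eqref{eq:ray}, we have $0\in\partial Y$ and $\nu_n\geq0$. If the tangential Hessian is positive definite, Lemma \ref{le:sard}(a) gives $\nu_n>0$, and Theorem \ref{th:nondeg} applies.

Suppose that $x_0$ is positively curved. If $\nu_n>0$, then $Y=\{y_n>\beta(y')\}$ near $0$ with $\beta\in C^2$, and $(H3)$ holds with $d=\nu_n(y_n-\beta(y'))$. If $\nu_n=0$, then $\partial_{nn}d_0(0)\leq0$ by \eqref{eq:ray}, and equality is excluded by Lemma \ref{le:sard}(b). Hence, near $0$,
\[
D^2d_0\,\xi\cdot\xi\leq-c\,\xi_n^2+C|\xi'||\xi_n|+C|\xi'|^2\leq C'|\xi'|^2 .
\]
So $(H3)$ holds with a multiple of $d_0$. In both cases Theorem \ref{th:curved} applies.
\end{proof}

On the convex hull of $X$, simplicity need not be assumed. The following is our main theorem.

\begin{theorem}\label{th:main}
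Let $X,Y\subset\R^n$ be bounded $C^2$ open sets of equal volume. Let $\partial^+X$ be the set of positively curved points of $\partial X$ which lie on the boundary of the convex hull of $X$. Then
\[
\Hn(\Sigma\cap\partial^+X)=0 .
\]
In particular:

(a) if $X$ is convex and its Gauss curvature is positive almost everywhere, then $\Hn(\Sigma)=0$;

(b) for any $X$ and almost every unit vector $e$, the maximum of $x\cdot e$ over $\overline X$ is attained at a regular point.

\noindent If the boundaries are $C^\infty$, the same statements hold with $C^\infty$ in place of $C^{1,\alpha}$ in the definition of regular points.
\end{theorem}

\begin{proof}
By Theorem \ref{th:simple}(b), it is enough to show that almost every point of $\partial^+X$ is simple. We work in a chart in which $D^2\gamma>0$. There the Gauss map is a local $C^1$ diffeomorphism. Since the support function of $X$ is differentiable almost everywhere, for almost every $x\in\partial^+X$ the tangent hyperplane at $x$ meets $\overline X$ only at $x$. Let $E$ be the set of $x'$ such that $x=(x',\gamma(x'))\in\partial^+X$ has this property, $\varphi$ is twice differentiable at $x'$, and Lemma \ref{le:sard} holds at $x'$.

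For $x'\in E$, every $y$ with $(x,y)\in\Gamma$ is of the form $\ell(x',s)$. Let $s_0=s_0(x')$ be the largest such $s$, and let $y_0=\ell(x',s_0)$. Consider $y=\ell(x',s)$ with $s<s_0$. Then
\[
z\cdot y-u(z)=\big(z\cdot y_0-u(z)\big)-(s_0-s)\,z\cdot N(x').
\]
Over $\overline X$, the first term is largest at $z=x$, and $z\cdot N(x')$ is smallest only at $z=x$. Hence $v$ is differentiable at $y$, with $Dv(y)=x\in\partial X$. Since $Dv\in X$ a.e.\ in $Y$, the image under $\ell$ of $\{(x',s):x'\in E,\ s<s_0(x')\}$ meets $Y$ in a null set. On the other hand,
\begin{equation}\label{eq:pos}
A(x',s)=A(x',s_0)+(s_0-s)D^2\gamma(x')>0\quad\text{for }s<s_0 .
\end{equation}
As in the proof of Lemma \ref{le:sard}, we may replace $\ell$ by a $C^1$ map after removing from $E$ a set of small measure. By \eqref{eq:dl} its Jacobian is $\det A$, so it is a local diffeomorphism near each of these points $(x',s)$. It follows that for a.e.\ $x'\in E$ we have $\ell(x',s)\notin Y$ for a.e.\ $s<s_0$. As $Y$ is open, this holds for all $s<s_0$.

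Fix such an $x'$. If $\ell(x',s)\in\partial Y$ for some $s<s_0$, then the line is tangent to $\partial Y$ there, because it does not enter $Y$. This contradicts Lemma \ref{le:sard}(a) and \eqref{eq:pos}. So $y_0$ is the only point with $(x,y_0)\in\Gamma$.

Normalize at $(x,y_0)$. Then $(H2)$ holds by \eqref{eq:taylor}. Suppose $(z,0)\in\Gamma$ with $z\neq0$. Then $u$ vanishes on the segment $[0,z]$, and $z_n>0$ by the definition of $E$. For small $\lambda>0$, the point $\lambda z$ lies in $X$ and violates \eqref{eq:xn}. Thus $x$ is simple.

Statement (a) is immediate. For (b), the maximum points lie on the convex hull and have nonnegative principal curvatures. The Gauss map is $C^1$, so it sends to null sets both $\Sigma\cap\partial^+X$ and the set where the Gauss curvature vanishes. The last assertion follows from Remark \ref{re:smooth}.
\end{proof}

Finally, we show that Theorem \ref{th:simple}(b) fails without the curvature assumption. The construction uses the classical description of planar solutions of $\det D^2u=1$ by holomorphic functions, which comes from the partial Legendre transform.

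\begin{theorem}\label{th:counter}
Let $K\subset\R$ be a nonempty compact set with empty interior. There are bounded, simply connected $C^\infty$ domains $X,Y\subset\R^2$ of equal area, with $Y$ convex, such that $T$ extends to a homeomorphism of $\overline X$ onto $\overline Y$ and
\[
\Sigma=\{(\xi,\gamma(\xi)):\xi\in K\}
\]
for a smooth function $\gamma$. In particular, $\mathcal H^1(\Sigma)>0$ if $|K|>0$.
\end{theorem}

\begin{proof}
Choose $\chi\in C_c^\infty(\R)$ with $0\leq\chi\leq\pi/4$ and $\{\chi=\pi/4\}=K$. On the half-plane $\mathbb H=\{\zeta=\xi+i\eta:\eta>0\}$, let $F$ be holomorphic with
\[
F'(\zeta)=a+ib=\exp\Big(\frac{i\pi}4+\frac1\pi\int_\R\frac{\chi(s)}{s-\zeta}\,ds\Big).
\]
Then $F$ is smooth on $\overline{\mathbb H}$, $F'$ does not vanish there, and $F'\to e^{i\pi/4}$ at infinity. The argument of $F'$ is $\pi/4$ plus the Poisson integral of $\chi$. Hence $a>0$ on $\overline{\mathbb H}\setminus K$ and $a=0$ on $K$.

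Put $\gamma(\xi)=\operatorname{Im}F(\xi)$ and
\[
\mathbf x(\zeta)=(\xi,\operatorname{Im}F(\zeta)),\qquad\mathbf y(\zeta)=(\operatorname{Re}F(\zeta),\eta).
\]
We have $\partial_\eta\operatorname{Im}F=\partial_\xi\operatorname{Re}F=a$. Since $K$ has empty interior, $\operatorname{Im}F$ is strictly increasing in $\eta$ and $\operatorname{Re}F$ is strictly increasing in $\xi$. Both maps are proper. So $\mathbf x$ is a homeomorphism of $\overline{\mathbb H}$ onto $\{x_2\geq\gamma(x_1)\}$, and $\mathbf y$ is a homeomorphism of $\overline{\mathbb H}$ onto itself. Both have Jacobian $a$, so away from $K$ they are smooth diffeomorphisms up to the boundary. A direct computation shows that $S=\mathbf x\circ\mathbf y^{-1}$ satisfies
\[
DS=\frac1a\begin{pmatrix}1&b\\ b&a^2+b^2\end{pmatrix},\qquad
(DS)^{-1}=\frac1a\begin{pmatrix}a^2+b^2&-b\\ -b&1\end{pmatrix}.
\]
Thus $S$ preserves area and is the gradient of a convex function on $\mathbb H$.

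Let $Y\subset\mathbb H$ be a bounded smooth convex domain whose boundary contains a segment of the real axis with $\mathbf y(K)$ in its relative interior. Let $X=S(Y)$. Near $\mathbf x(K)$ the domain $X$ coincides with $\{x_2>\gamma(x_1)\}$. Elsewhere it is the image of $Y$ under a smooth diffeomorphism. So $X$ is smooth. By Brenier's theorem, $S$ is the optimal map from $Y$ to $X$, and therefore $T=S^{-1}$. This map is smooth on $\overline X\setminus\mathbf x(K)$, while $|DT|\geq1/a$ is unbounded near each point of $\mathbf x(K)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Andriyanova and S. Chen, Boundary $C^{1,\alpha}$ regularity of potential functions in optimal transportation with quadratic cost, \emph{Anal. PDE} 9 (2016).

\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{C1} L. A. Caffarelli, The regularity of mappings with a convex potential, \emph{J. Amer. Math. Soc.} 5 (1992).

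\bibitem{C2} L. A. Caffarelli, Boundary regularity of maps with convex potentials II, \emph{Ann. of Math.} 144 (1996).

\bibitem{CF} S. Chen and A. Figalli, Boundary $\varepsilon$-regularity in optimal transportation, \emph{Adv. Math.} 273 (2015).

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, Hausdorff dimension of the singular set in optimal transport, arXiv:2610.28228.

\bibitem{CLL} S. Chen, Y. Li and J. Liu, Optimal (partial) transport to non-convex polygonal domains, arXiv:2311.15655.

\bibitem{CLW} S. Chen, J. Liu and X.-J. Wang, Global regularity for the Monge--Amp\`ere equation with natural boundary condition, \emph{Ann. of Math.} 194 (2021).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$, \emph{Comm. Pure Appl. Math.} 30 (1977).

\bibitem{CT} T. C. Collins and F. Tong, Boundary regularity of optimal transport maps on convex domains, arXiv:2507.05395.

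\bibitem{De} P. Delano\"e, Classical solvability in dimension two of the second boundary-value problem associated with the Monge--Amp\`ere operator, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991).

\bibitem{DF} G. De Philippis and A. Figalli, Partial regularity for optimal transport maps, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 121 (2015).

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{F1} A. Figalli, Regularity properties of optimal maps between nonconvex domains in the plane, \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{F2} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{FK} A. Figalli and Y.-H. Kim, Partial regularity of Brenier solutions of the Monge--Amp\`ere equation, \emph{Discrete Contin. Dyn. Syst.} 28 (2010).

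\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GO} M. Goldman and F. Otto, A variational proof of partial regularity for optimal transportation maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem{J} Y. Jhaveri, On the (in)stability of the identity map in optimal transportation, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{MR} R. McCann and A. Rakshit, Discontinuities in optimal transport between nonconvex domains, arXiv:2611.03950.

\bibitem{MO} T. Miura and F. Otto, Sharp boundary $\varepsilon$-regularity of optimal transport maps, \emph{Adv. Math.} 381 (2021); arXiv:2002.08668.

\bibitem{U} J. Urbas, On the second boundary value problem for equations of Monge--Amp\`ere type, \emph{J. Reine Angew. Math.} 487 (1997).

\end{thebibliography}

\end{document}
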